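\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{prob}[prop]{Problem}
\newcommand{\HP}{\mathbf{HP}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}

\title{Minimal surfaces with constant curvature in the quaternionic projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}: We classify the minimal surfaces of constant Gauss curvature in $\HP^n$ without assuming homogeneity, compactness or completeness. The curvature cannot be negative. If it is positive, the surface is a piece of a minimal two-sphere from the known list. If it is zero, the surface is a piece of an orbit of an abelian subgroup of $Sp(n+1)$. It follows that a minimal surface of constant curvature in $\CP^n$ has constant K\"ahler angle. Negative constant curvature is excluded in every irreducible symmetric space of compact type.

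\tableofcontents

\section{Introduction}
Minimal two-spheres of constant curvature in round spheres were determined by E.~Calabi \cite{Ca2} and by M.~do Carmo and N.~Wallach \cite{DW}. In that setting the local problem is also solved. Wallach \cite{Wa} showed that pieces of positive curvature extend to the whole two-sphere, and R.~Bryant \cite{Br} showed that negative curvature does not occur and described the flat surfaces. In $\CP^n$, S.~Bando and Y.~Ohnita \cite{BO} and J.~Bolton, G.R.~Jensen, M.~Rigoli and L.M.~Woodward \cite{BJRW} proved that the two-spheres are the Veronese surfaces. The local problem in $\CP^n$ was solved by Calabi \cite{Ca1} for holomorphic curves, by Ohnita \cite{Oh1} for constant K\"ahler angle, and by K.~Kenmotsu and K.~Masuda \cite{KM} for $n=2$; see the survey \cite{Ke2}. As far as we know, it has remained open for $n\geq3$.

For $\HP^n$, Ohnita \cite{Oh2} conjectured a list of the minimal two-spheres of constant curvature, and L.~He and X.X.~Jiao \cite{HJ} treated $n=2$ under an unramifiedness condition. J.~Fei and He \cite{FH} and Fei, C.K.~Peng and X.W.~Xu \cite{FPX} classified the homogeneous ones and found that the list must be enlarged. Further examples, some of them non-homogeneous, were obtained from horizontal Veronese surfaces by Chen--Jiao, Zhang--Jiao and Jiao--Xu--Xin (see the references in \cite{JJ1}). Very recently Z.H.~Jie and Jiao \cite{JJ1,JJ2} classified all immersed minimal two-spheres of constant curvature in $\HP^n$. Their arguments start from the structure theory of harmonic maps of the closed two-sphere, which is not available on an open surface. Flat minimal surfaces have been studied in the totally real case \cite{HZ,DH}. So the counterpart of Bryant's theorem remains to be found.

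\begin{prob}
Determine all minimal surfaces of constant Gauss curvature in $\HP^n$, with no global hypothesis.
\end{prob}

We solve this problem for all $n$ and all values of the curvature. The metric of $\HP^n$ has maximal sectional curvature $4$, and $V_d$, $u_\lambda$, $J_k$, $J$ are defined in Section 2.

\begin{theo}\label{main}
Let $f:M\to\HP^n$ be a minimal immersion of a connected, simply connected surface, not necessarily complete, with constant Gauss curvature $K$. Then $K\geq0$, and $f=\tilde f\circ\gamma$, where $\gamma$ is a local isometry into $S^2=SU(2)/T$ or $\R^2$ and $\tilde f$ is congruent to one of the following.

\emph{(1)} $[g]\mapsto[\iota(gu_\lambda)]$, where $d\geq1$ and $\iota:V_d\to\C^{2n+2}$ is a complex linear isometric embedding with $\big(\iota(gu_{\lambda\pm2}),J\iota(gu_\lambda)\big)=0$ for all $g\in SU(2)$. Here $K=8/[(d+1)^2-(\lambda^2+1)]$.

\emph{(2)} $[g]\mapsto\big[\sqrt{m_1/(m_1+m_2)}\,gu_1,\ \sqrt{m_2/(m_1+m_2)}\,gu_1\big]$ in $V_{2m_1-1}\oplus V_{2m_2-1}$, with the quaternionic structure $J_{m_1}\oplus(-J_{m_2})$, where $0\leq m_1<m_2$ and $2\leq m_1+m_2\leq n+1$. Here $K=4/(m_1^2+m_2^2-1)$.

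\emph{(3)} $x\mapsto[q_0e^{i\langle k_0,x\rangle},\ldots,q_ne^{i\langle k_n,x\rangle}]$, where $k_l\in\R^2$, $q_l\in\mathbf H$, $\sum|q_l|^2=1$, and the linear map $\ba(v)=\sum_l\langle k_l,v\rangle q_li\bar q_l$ satisfies, for all $v\in\R^2$ and all $l$,
\begin{equation}\label{flatcond}
\sum_l|q_l|^2\langle k_l,v\rangle^2=|v|^2+|\ba(v)|^2,\qquad
(2-|k_l|^2-|\ba|^2)\,q_l=2\,\ba(k_l)\,q_l\,i .
\end{equation}
Here $|\ba|$ is the Hilbert--Schmidt norm of $\ba$, and $K=0$.

Conversely, all these maps are minimal immersions with the stated curvature.
\end{theo}

The surfaces (1) are the twistor projections of horizontal Veronese surfaces; a matrix description of the admissible $\iota$ is given in \cite{JJ1}. The surfaces (2) are $f_1$, $f_{m_1,m_2}$ and $f'_{m_1,m_2}$ of \cite{FPX} with $m_1<m_2$, and the other surfaces of \cite{FPX} belong to (1). For $M=S^2$ the theorem is due to Jie and Jiao, although our proof is independent of theirs. What is new is that every local piece of positive curvature closes up, that negative curvature is impossible, and that every flat piece is homogeneous. Since $\CP^n$ is totally geodesic in $\HP^n$, we also obtain

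\begin{coro}\label{cpn}
A connected minimal surface of constant Gauss curvature in $\CP^n$ has constant K\"ahler angle. It is either a piece of a Veronese surface, or flat and totally real.
\end{coro}

The flat totally real surfaces were described by Kenmotsu \cite{Ke1}. Part of our argument works for much more general targets. For a map $\phi$ of a Riemann surface into $U(m)$, put $A=\frac12\phi^{-1}\p\phi$ and $g_\phi=|A|^2|dz|^2$, where $|A|^2=\tr AA^*$.

\begin{theo}\label{unitary}
Let $\phi:M\to U(m)$ be a harmonic map of a connected, simply connected Riemann surface, and suppose that $g_\phi$ is a metric of constant curvature $K$. Then $K\geq0$, and $\phi=\tilde\phi\circ\gamma$, where $\gamma$ is a local isometry into the sphere or plane of curvature $K$, and $\tilde\phi$ is harmonic with $g_{\tilde\phi}$ equal to the given metric. In particular, no irreducible symmetric space of compact type contains a minimal surface of constant negative curvature.
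\end{theo}

The proof begins with the Grassmannian model of K.~Uhlenbeck \cite{Uh} and G.~Segal \cite{Se}, in which $g_\phi$ is induced by a holomorphic curve. We apply Calabi's diastasis argument \cite{Ca1} to the Pl\"ucker image of this curve in a Hilbert space, and so extend $\phi$ to a complete surface. (For constantly curved two-spheres in $U(m)$, see also R.~Pacheco and M.U.~Rehman \cite{PR}.) On the hyperbolic plane we then obtain two incompatible estimates for the growth of the extended solution. For $K\geq0$, a lemma on rank two connections over valued fields shows that the scalar invariants of the tautological connection are constant. Valuation and degree arguments for the closed sphere appear, in a different form, in \cite{JJ1,JJ2}. The last section integrates the resulting equations.

\section{Preliminaries}
\subsection{Representations of $SU(2)$}
Let $T$ be the diagonal torus. We give $S^2=SU(2)/T$ the standard metric $|dz|^2/(1+|z|^2)^2$ of curvature $4$, rescaled when necessary. A function $\psi$ on $SU(2)$ has \emph{weight} $\lambda$ if $\psi(g\,\mathrm{diag}(t,\bar t))=t^\lambda\psi(g)$. Let $V_d$ be the irreducible representation of dimension $d+1$, with orthonormal weight basis $u_\lambda$, $\lambda=d,d-2,\ldots,-d$. We put $u_\lambda=0$ for other $\lambda$, and $V_{-1}=0$. Let $D$ be the left invariant complex vector field which lifts $\p_z$ horizontally at the base point. The basis can be chosen so that
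\begin{equation}\label{D}
D(gu_\lambda)=a_\lambda\,gu_{\lambda-2},\quad \bar D(gu_\lambda)=-a_{\lambda+2}\,gu_{\lambda+2},\quad a_\lambda=\tfrac12\sqrt{(d+1)^2-(\lambda-1)^2}.
\end{equation}
On $V_{2k-1}$ let $J_k$ be the invariant antiunitary map with $J_ku_{-1}=u_1$. It satisfies $J_k^2=-1$.

The \emph{Veronese surface} $[g]\mapsto\C gu_\lambda$ is minimal in $P(V_d)$ and induces $a_\lambda^2+a_{\lambda+2}^2$ times the standard metric. By \cite{BO,BJRW}, every minimal two-sphere of constant curvature in a complex projective space is a Veronese surface followed by a linear isometric embedding.

\begin{lem}\label{rep}
Let $d,d'$ be odd and let $C:V_d\to V_{d'}$ be linear. If $(Cgu_1,gu_1)=(Cgu_{-1},gu_{-1})=0$ for all $g\in SU(2)$, then $C=0$.
\end{lem}

\emph{Proof}. Such maps form a submodule of $\mathrm{Hom}(V_d,V_{d'})$, and all its weights are even. If it is nonzero, it contains an eigenvector $C\neq0$ of the Casimir operator with $Cu_\lambda=c_\lambda u_\lambda$. The eigenvalue equation is a three-term recurrence for the $c_\lambda$, $|\lambda|\leq\min(d,d')$, with nonzero outer coefficients. Since $c_1=c_{-1}=0$, all $c_\lambda$ vanish, a contradiction.\hfill$\Box$

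\subsection{Harmonic maps into $U(m)$ and surfaces in $\HP^n$}
For a map $\phi$ into $U(m)$ and $\zeta=e^{i\theta}$, set
\[
\alpha=(1-\zeta^{-1})A\,dz-(1-\zeta)A^*d\bar z,\qquad \nabla=d+A\,dz-A^*d\bar z .
\]
The map $\phi$ is harmonic if and only if $d+\alpha$ is flat for all $\zeta$ \cite{Uh}. It is then real analytic, and $[\nabla_{\bar z},A]=0$. If $(d+\alpha)\psi=0$, then $\nabla_z\psi=\zeta^{-1}A\psi$ and $\nabla_{\bar z}\psi=-\zeta A^*\psi$. Hence
\begin{equation}\label{lap}
(\nabla_z\nabla_{\bar z}+\nabla_{\bar z}\nabla_z)\psi=-(A^*A+AA^*)\psi .
\end{equation}

We regard the left $\mathbf H$-space $\mathbf H^{n+1}$ as $\C^m$, $m=2n+2$, with Hermitian product $(u,v)=v^*u$. Left multiplication by $j$ is an antiunitary map $J$ with $J^2=-1$. A map $f:M\to\HP^n$ is the same as a $J$-invariant subbundle $E\subset M\times\C^m$ of rank two. Let $\Pi$ be the projection onto $E$ and put $\phi=2\Pi-1$. This corresponds to a totally geodesic homothetic embedding of $\HP^n$ in $U(m)$, so $f$ is harmonic exactly when $\phi$ is. Now $\nabla$ is the sum of the induced connections of $E$ and $E^\perp$, and $-A$ is the $(1,0)$-part of their second fundamental forms. Conjugation by $J$ interchanges $A^*A$ and $AA^*$, and it changes the sign of every traceless Hermitian endomorphism of $E$. Therefore
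\begin{equation}\label{quat}
(A^*A+AA^*)|_E=\tfrac12|A|^2,\qquad F:=[\nabla_{\bar z},\nabla_z]|_E=(A^*A-AA^*)|_E,\qquad \tr F=0 .
\end{equation}
If $f$ is conformal, its induced metric is $\frac12g_\phi$.

A line subbundle $L\subset E$ is a lift of $f$ through the twistor fibration $\CP^{2n+1}\to\HP^n$, which is a Riemannian submersion. The lift is horizontal exactly when $L$ is $\nabla$-parallel. In that case $L$ and $f$ induce the same metric, and $L$ is minimal if and only if $f$ is.

\subsection{The Grassmannian model}
We follow \cite{Se} and \cite[Chapter 7]{PS}. Let $\cH=L^2(S^1,\C^m)$, with the measure $d\theta/2\pi$. Let $\cH_+$ and $\cH_-$ be the closed spans of the modes $\zeta^k$ with $k\geq0$ and $k<0$. Write $P_\pm$ for the corresponding projections and $\pi_0$ for the projection onto the constants.

Let $\phi$ be harmonic near $z=0$. Define $\Phi(z,\zeta)\in U(m)$ by $\Phi^{-1}d\Phi=\alpha$ and $\Phi(0,\zeta)=1$, so that $\phi=\phi(0)\Phi(\cdot,-1)$. Let $P=\Phi P_+\Phi^{-1}$ be the projection onto $W(z)=\Phi(z)\cH_+$. Then
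\[
\p P=-\Phi\,\zeta^{-1}A\,\pi_0\,\Phi^{-1}.
\]
Thus $\p P$ has Hilbert--Schmidt norm $|A|$, and $(1-P)\pb P=0$. It follows that near $0$ the space $W(z)$ is the graph of a Hilbert--Schmidt operator $X(z):\cH_+\to\cH_-$, which is holomorphic in $z$, with $X(0)=0$. The usual formula for the K\"ahler potential of a Grassmannian gives
\begin{equation}\label{pot}
\p\pb\log\det(1+X^*X)=\|\p P\|_{HS}^2=|A|^2 .
\end{equation}
Let $\Psi(z)=(\Lambda^kX(z))_{k\geq0}$ be the Pl\"ucker vector. It is a holomorphic map into a Hilbert space $\mathcal F$, whose orthonormal coordinates are the finite minors of $X(z)$. We have
\[
\tau(z,w):=\det\big(1+X(\bar w)^*X(z)\big)=\big(\Psi(z),\Psi(\bar w)\big).
\]
Finally, $P_+PP_+=(1+X^*X)^{-1}$ and $P_-(1-P)P_-=(1+XX^*)^{-1}$. The sum of these two operators is $1-(P-P_+)^2$, so
\begin{equation}\label{angles}
\det\big(1-(P-P_+)^2\big)=\tau(z,\bar z)^{-2}.
\end{equation}

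\section{Harmonic maps with constant curvature in $U(m)$}
Suppose that $g_\phi$ has constant curvature. In a suitable coordinate centred at any given point,
\[
|A|^2=\frac{\nu}{y^2},\qquad y=1+\kappa|z|^2,\qquad \nu>0,\quad\kappa\in\{1,0,-1\}.
\]
Let $\mathbf D_\kappa$ be the unit disc if $\kappa=-1$, and $\C$ otherwise. From (\ref{pot}) and $\tau(z,0)=\tau(0,w)=1$ we obtain
\begin{equation}\label{tau}
\tau(z,w)=(1+\kappa zw)^{\nu/\kappa}\quad(\kappa\neq0),\qquad \tau(z,w)=e^{\nu zw}\quad(\kappa=0).
\end{equation}

\begin{prop}\label{ext}
The maps $X$, $\Phi$ and $\phi$ extend real analytically to $\mathbf D_\kappa$, and all the formulas above hold there. If $\kappa=1$, then $\nu$ is an integer, $\Psi$ is a polynomial, and $\phi$ extends harmonically to $S^2$.
\end{prop}

\emph{Proof}. Write $\tau=\sum c_k(zw)^k$ and $\Psi=\sum\Psi_kz^k$. The vectors $\Psi_k$ are mutually orthogonal, with $\|\Psi_k\|^2=c_k$. For $\kappa=1$ this gives $\binom{\nu}{k}\geq0$ for all $k$, so $\nu$ is an integer and the series is finite. In every case the series for $\Psi$ converges on $\mathbf D_\kappa$. Its component $X$ therefore extends holomorphically, and the projection $P$ onto the graph of $X$ extends real analytically.

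Near $0$, the operator $P-\zeta P\zeta^{-1}$ is the projection onto $\Phi\C^m$. By analyticity it is a projection of rank $m$ on all of $\mathbf D_\kappa$. Radial parallel transport gives a real analytic orthonormal frame $\hat\Phi:\C^m\to\cH$ of its range. Define matrix one-forms on $\mathbf D_\kappa$ by $\beta_l=\hat\Phi^*\zeta^{-l}d\hat\Phi$. Near $0$ we have $\hat\Phi=\Phi u$ with $u(z)\in U(m)$, and so
\[
\beta_{-1}+\beta_0+\beta_1=u^{-1}du,\qquad \beta_{-1}=-u^{-1}Au\,dz .
\]
By analyticity, $\beta_{-1}+\beta_0+\beta_1$ is flat and skew-Hermitian on $\mathbf D_\kappa$. Hence $u$ extends, and then so does $A$. Flatness of $d+\alpha$ persists, so $\Phi$ and $\phi$ extend. The remaining identities persist for the same reason.

If $\kappa=1$, we have extended $\phi$ to the complement of the antipode of the base point. The extensions from two different base points agree on their connected common domain, and together they cover $S^2$.\hfill$\Box$

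\vspace{0.3cm}

Assume now that $\kappa=-1$. We measure distances in the metric $|dz|^2/y^2$. At distance $r$ from the base point,
\begin{equation}\label{slow}
|z|=\tanh r,\qquad \tau(z,\bar z)=(\cosh r)^{2\nu}\leq e^{2\nu r}.
\end{equation}
Consider the Hermitian loop $S(z)=i(\p_\theta\Phi)\Phi^{-1}$. It satisfies $S(0)=0$ and $dS=i\Phi(\p_\theta\alpha)\Phi^{-1}$. On unit vectors, $\p_\theta\alpha$ and $\p_\theta^2\alpha$ are bounded by $2\sqrt\nu$. Integration along a geodesic therefore gives
\begin{equation}\label{Sbound}
|S(z)|\leq Cr,\qquad |\p_\theta S(z)|\leq C(r+r^2),
\end{equation}
where $C$ depends only on $\nu$. A change of base point conjugates $S(z)-S(z')$ by a unitary loop. So the function
\[
\omega(r)=\sup\big\{\|S(z)-S(z')\|_{L^2}:\ \mathrm{dist}(z,z')\leq r\big\}
\]
does not depend on the base point. It is subadditive and at most $Cr$, and we may put
\[
v=\lim_{r\to\infty}\omega(r)/r=\inf_{r>0}\omega(r)/r .
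\]
The next two lemmas contradict each other.

\begin{lem}\label{vpos}
If $\kappa=-1$, then $v>0$.
\end{lem}

\emph{Proof}. Use the Fourier basis of $\cH$, and give a basis vector of mode $\zeta^k$ the weight $|k+\frac12|$. The coordinates of $\Psi$ are the minors $X_{II'}$, where $I$ and $I'$ are finite sets of basis vectors of $\cH_-$ and $\cH_+$. The numbers $|X_{II'}|^2/\tau(z,\bar z)$ form a probability distribution. Multiply one row or column of $X$ by a parameter and differentiate $\det(1+X^*X)$. This shows that a basis vector $e$ lies in $I$ with probability $\|Pe\|^2$ if $e\in\cH_-$, and in $I'$ with probability $\|(1-P)e\|^2$ if $e\in\cH_+$. If $\Phi^{-1}=\sum\Gamma_l\zeta^l$, the expected total weight of $I\cup I'$ is therefore
\[
\sum_{k<0}|k+\tfrac12|\sum_{l\geq-k}|\Gamma_l|^2+\sum_{k\geq0}(k+\tfrac12)\sum_{l<-k}|\Gamma_l|^2
=\tfrac12\sum_ll^2|\Gamma_l|^2=\tfrac12\|S(z)\|_{L^2}^2 .
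\]
Let $\mathcal F_r$ be spanned by the coordinates of total weight at most $\omega(r)^2$, and let $Q$ be the projection onto it. By Markov's inequality, $\|Q\Psi(z)\|^2\geq\frac12\tau(z,\bar z)$ on the circle $|z|=t:=\tanh r$. For every $s>0$,
\[
\dim\mathcal F_r\leq e^{s\omega(r)^2}\prod_{k\in\mathbf Z}\big(1+e^{-s|k+1/2|}\big)^m\leq e^{s\omega(r)^2+2m/s}.
\]
Hence $\dim\mathcal F_r\leq e^{2\sqrt{2m}\,\omega(r)}$.

Now average over the circle. The vectors $\Psi_k/\sqrt{c_k}$ are orthonormal, and $c_k=O(k^{\nu-1})$. Thus
\[
\tfrac12(1-t^2)^{-\nu}\leq\sum_kt^{2k}\|Q\Psi_k\|^2\leq\dim\mathcal F_r\cdot\max_kc_kt^{2k}\leq C\dim\mathcal F_r\cdot(1-t^2)^{-\max(\nu-1,0)} .
\]
Since $1-t^2\leq4e^{-2r}$, we conclude that $v\geq\min(\nu,1)/\sqrt{2m}$.\hfill$\Box$

\begin{lem}\label{vzero}
If $\kappa=-1$, then $v=0$.
\end{lem}

\emph{Proof}. Suppose $v>0$. Then there are points $z,z'$ at arbitrarily large distance $r$ with $\|S(z)-S(z')\|_{L^2}\geq vr-1$. Take $z'$ as the base point and write $S=S(z)$. Fix a small $\varepsilon>0$. Below, $C,c_0,c_1,c_2$ are positive constants depending only on $m,\nu,v$, and $r\to\infty$ with $\varepsilon$ fixed.

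We first approximate $S$ by a slowly varying loop. Let $z''$ be the point of the geodesic from $z'$ to $z$ at distance $\varepsilon^2r$ from $z'$. Put
\[
V=\frac{S(z'')}{\varepsilon^2},\qquad V'=\frac{S-S(z'')}{1-\varepsilon^2},\qquad\text{so that}\quad S=\varepsilon^2V+(1-\varepsilon^2)V'.
\]
By the definition of $v$, the $L^2$-norms of $V$ and $V'$ are at most $vr+o(r)$. Hence
\[
\varepsilon^2(1-\varepsilon^2)\|V-V'\|^2=\varepsilon^2\|V\|^2+(1-\varepsilon^2)\|V'\|^2-\|S\|^2=o(r^2).
\]
Together with (\ref{Sbound}) at $z''$, this gives, for large $r$,
\begin{equation}\label{V}
\|S-V\|_{L^2}=o(r),\qquad |V|\leq Cr,\qquad|\p_\theta V|\leq C\varepsilon^2r^2 .
\end{equation}

Divide $S^1$ into $q=\lceil\varepsilon r\rceil$ equal arcs. On each arc $V$ varies by at most $C\varepsilon r$. Since $\|V\|_{L^2}\geq vr-o(r)$ and $|V|\leq Cr$, the set where $|V|\geq vr/2$ has measure bounded below. On all but $o(q)$ arcs, the mean of $|S-V|^2$ is at most $\varepsilon^2r^2$. So at least $c_0q$ arcs satisfy this bound and also contain a point at which $V$ has an eigenvalue $\mu$ with $|\mu|\geq c_1r$.

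Take such an arc $[\theta_0,\theta_0+2\pi/q]$, and let $\xi$ be a unit eigenvector for $\mu$. For each $k\in2q\mathbf Z$ with $-k/\mu\in[\frac13,\frac23]$, define
\[
u(\theta)=\sqrt{2q}\,\sin\frac{q(\theta-\theta_0)}2\;e^{ik\theta}\xi
\]
on the arc, and $u=0$ elsewhere. All these functions, for all the chosen arcs, are orthonormal. If $\varepsilon$ is small, there are at least $c_2r$ of them. With $D_0=-i\p_\theta$, they satisfy
\[
\|(D_0-k)u\|=q/2\leq\varepsilon r,\qquad\|(D_0+S-k-\mu)u\|\leq C\varepsilon r .
\]
Now $P_+$ and $P$ are the spectral projections on $[0,\infty)$ of $D_0$ and of $\Phi D_0\Phi^{-1}=D_0+S$. The numbers $k$ and $k+\mu$ have opposite signs and absolute values at least $c_1r/3$. So one of $P_+u$ and $Pu$ is within $C\varepsilon$ of $u$, and the other is within $C\varepsilon$ of $0$. For $B=1-(P-P_+)^2$ this gives $(Bu,u)\leq C\varepsilon$.

As $0\leq B\leq1$, Hadamard's inequality yields $\det B\leq\prod_u(Bu,u)\leq(C\varepsilon)^{c_2r}$ when $C\varepsilon<1$. But $\det B\geq e^{-4\nu r}$ by (\ref{angles}) and (\ref{slow}). This is impossible for small $\varepsilon$.\hfill$\Box$

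\vspace{0.3cm}

\emph{Proof of Theorem \ref{unitary}}. Lemmas \ref{vpos} and \ref{vzero} exclude $K<0$. For $K\geq0$, let $\gamma$ be the developing map and let $\tilde\phi$ be the extension from Proposition \ref{ext}. The analytic maps $\phi$ and $\tilde\phi\circ\gamma$ agree on an open set, hence everywhere. For the last assertion, the Cartan map followed by the adjoint representation is a totally geodesic homothetic immersion of the symmetric space into some $U(m)$. For a conformal map, $g_\phi$ is a constant multiple of the induced metric.\hfill$\Box$

\section{The tautological connection of minimal surfaces in $\HP^n$}
Let $f$ be minimal in $\HP^n$ with constant curvature. Apply Theorem \ref{unitary} to $\phi=2\Pi-1$. By analyticity the extension is again a conformal map into $\HP^n$. So from now on $f$ is defined on $S^2$ ($\kappa=1$) or on $\C$ ($\kappa=0$), and its induced metric is $N|dz|^2/y^2$ with $N=\nu/2$.

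We treat $w=\bar z$ as an independent variable, so that $y=1+\kappa zw$ and $\pb=\p_w$. For $\kappa=1$ let $\cO=\C[z,w,y^{-1}]$. For $\kappa=0$ let $\cO$ be the ring of entire functions of finite order on $\C^2$. Let $\KK$ be the field of fractions of $\cO$. An element of $\cO$ is determined by its restriction to $w=\bar z$.

\begin{lem}\label{frame}
Over $\C$, the bundle $E$ has a $\nabla$-holomorphic frame with Gram matrix $G\in SL_2(\cO)$. It also has a section $\sigma\not\equiv0$, whose coefficients in this frame lie in $\cO$, such that
\begin{equation}\label{taka}
(\nabla_z\nabla_{\bar z}+\nabla_{\bar z}\nabla_z)\sigma=-Ny^{-2}\sigma .
\end{equation}
\end{lem}

\emph{Proof}. Put $Y(z)=1+X(z):\cH_+\to\cH$ and $Z=X(\bar w)^*X(z)$. The polarization of $P$ is
\[
P(z,w)=Y(z)(1+Z)^{-1}Y(\bar w)^* .
\]
We have $\|Y(z)\|\leq\|\Psi(z)\|$. The standard bound for the adjugate of $1+Z$, followed by the Cauchy--Schwarz inequality, gives
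\[
|\tau(z,w)|\,\|(1+Z)^{-1}\|\leq\det(1+|Z|)=\sum_k\|\Lambda^kZ\|_1\leq\|\Psi(z)\|\,\|\Psi(\bar w)\| .
\]
Put $P_0=P-\zeta P\zeta^{-1}=\Phi\pi_0\Phi^{-1}$. By (\ref{tau}) and Liouville's theorem, $(P_0u,u')\in\cO$ whenever each of $u,u'$ is either a fixed vector or of the form $Y(z)e$ with $e$ fixed.

Let $e_1,e_2$ be an orthonormal basis of the fibre $E_0$, and set
\[
\sigma_l=\pi_0(\Phi^{-1}Ye_l),\qquad\sigma=\pi_0(\Phi^{-1}e_1).
\]
These are sections of $E$. Indeed $\Phi(z,-\zeta)=\phi(0)\Phi(z,\zeta)\phi(z)$, since both sides solve the same initial value problem. So the involution $u(\zeta)\mapsto\phi(0)u(-\zeta)$ preserves $W(z)$ and $\cH_\pm$, and it fixes $e_l$ and $Ye_l$. For any vector $u$ which it fixes, $\pi_0(\Phi^{-1}u)$ is fixed by $\phi(z)$.

The function $\psi=\Phi^{-1}Ye_l$ takes values in $\cH_+$ and satisfies $\nabla_{\bar z}\psi=-\zeta A^*\psi$. Hence $\nabla_{\bar z}\sigma_l=0$. The entries $(\sigma_l,\sigma_k)=(P_0Ye_l,Ye_k)$ of $G$ lie in $\cO$. Since $P(z,0)=Y(z)P_+$ and $\zeta^{-1}Ye_l\in\cH_-$, we get $G(z,0)=1$, and by symmetry $G(0,w)=1$. Also $\p\pb\log\det G=\tr F=0$ near the origin. So $\det G=1$.

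Finally, $\sigma(0)=e_1$ and $(\sigma,\sigma_l)=(P_0e_1,Ye_l)\in\cO$. Equation (\ref{taka}) is the constant Fourier coefficient of (\ref{lap}) for $\psi=\Phi^{-1}e_1$, in view of (\ref{quat}).\hfill$\Box$

\vspace{0.3cm}

In this frame $\nabla_z=\p+G^{-1}\p G$ and $\nabla_w=\pb$ act on $\KK^2$. The next lemma uses both that $E$ has rank two and that the right side of (\ref{taka}) is a scalar multiple of $\sigma$.

\begin{lem}\label{tame}
Let $|\cdot|$ be a Krull valuation of $\KK$, written multiplicatively. Suppose that $t\in\KK^*$ satisfies $|Ny^{-2}|\leq|t|^2$ and $|\p x|,|\pb x|\leq|t||x|$ for all $x\in\KK$. Then $\KK^2$ has a basis in which $\nabla_z=\p+a$ and $\nabla_w=\pb+b$, with $|a_{kl}|,|b_{kl}|\leq|t|$ for all $k,l$.
\end{lem}

\emph{Proof}. Write $G=g_1\,\mathrm{diag}(h_1,h_2)\,g_2$, where $g_1,g_2$ are invertible over the valuation ring and $|h_2|\leq|h_1|$. Take the columns of $g_2^{-1}$ as a basis. Then all $b_{kl}$ and $a_{11},a_{22}$ have value at most $|t|$, while
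\[
|a_{12}|\leq|t||h_2/h_1|,\qquad|a_{21}|\leq|t||h_1/h_2| .
\]
Choose $\rho$ with $|\rho|=\max(|h_2/h_1|,|b_{12}/t|)\leq1$, and multiply the first basis vector by $\rho$. This divides $a_{12},b_{12}$ by $\rho$, multiplies $a_{21},b_{21}$ by $\rho$, and adds logarithmic derivatives to the diagonal. Now all entries other than $a_{21}$ have value at most $|t|$. If $|\rho|=|h_2/h_1|$, the same holds for $a_{21}$.

Otherwise $|b_{12}|=|t|$ in the new basis. Let $x_1,x_2$ be the coordinates of $\sigma$, and put $\|\sigma\|=\max(|x_1|,|x_2|)\neq0$. In (\ref{taka}), every term not containing $a_{21}$ has value at most $|t|^2\|\sigma\|$. So the same bound holds for both components of the sum of the other terms, namely
\[
b_{12}a_{21}x_1\qquad\text{and}\qquad a_{21}(\pb x_1+b_{11}x_1+b_{12}x_2)+(\pb+b_{22})(a_{21}x_1).
\]
The first gives $|a_{21}x_1|\leq|t|\|\sigma\|$. The second then gives $|a_{21}x_2|\leq|t|\|\sigma\|$. Hence $|a_{21}|\leq|t|$.\hfill$\Box$

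\begin{prop}\label{const}
Put $s=y^2F$.

\emph{(a)} If $\kappa=1$, the functions $\tr s^2$, $y^2\tr(\nabla_zs\,\nabla_{\bar z}s)$ and $y^2\tr(s[\nabla_zs,\nabla_{\bar z}s])$ are constant.

\emph{(b)} If $\kappa=0$, the trace of every product of $F$ and its iterated covariant derivatives is constant.
\end{prop}

\emph{Proof}. Let $u$ be one of these functions. It lies in $\cO$ by Lemma \ref{frame}, and it can be computed in any basis of $\KK^2$. In the basis of Lemma \ref{tame} the entries of $F$ have value at most $|t|^2$, and each covariant derivative costs one more factor $|t|$.

(a) Use the valuation given by the order of vanishing along $y=0$, with $t=1/y$. We get $|u|\leq1$, so $u$ is a polynomial in $z,\bar z$. As $u$ is a smooth function on $S^2$, it is bounded, and therefore constant.

(b) Let $\mathcal B\subset\KK$ be the ring generated by $\C$ and all $\p x/x$ and $\pb x/x$, $x\in\KK^*$. Lemma \ref{tame} applies with $t=1$ to every valuation ring containing $\mathcal B$. So $u$ lies in all these rings, that is, $u$ is integral over $\mathcal B$. We use the lemma on the logarithmic derivative \cite{Vi}: for a nonzero meromorphic function $x$ of finite order on $\C^2$, the means of $\log^+|\p x/x|$ and $\log^+|\pb x/x|$ over the sphere of radius $r$ are $O(\log r)$, outside a set of $r$ of finite measure. The same estimate then holds for the elements of $\mathcal B$, and hence for $u$. Since $u$ is entire, it is a polynomial. The harmonic map $\phi$ has bounded gradient on $\C$, so by elliptic estimates all its derivatives are bounded. Thus $u$ is bounded on $w=\bar z$, and it is constant.\hfill$\Box$

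\vspace{0.3cm}

In particular, $s$ has constant eigenvalues $\pm s_0$. If $s_0\neq0$, its eigenbundles are $L$ and $JL$ for a line bundle $L$. For a local unit section $e$ of $L$, write
\[
\nabla_ze=\vartheta e+p\,Je,\qquad\nabla_{\bar z}e=-\bar\vartheta e+p'Je .
\]
In the frame $(e,Je)$ we have $s=\mathrm{diag}(s_0,-s_0)$ and
\begin{equation}\label{ds}
\nabla_zs=2s_0\begin{pmatrix}0&\bar p'\\ p&0\end{pmatrix},\qquad\nabla_{\bar z}s=(\nabla_zs)^* .
\end{equation}
So Proposition \ref{const} shows that $y|p|$ and $y|p'|$ are constant. Interchanging $L$ and $JL$ interchanges these two constants.

\section{Minimal surfaces with constant curvature in $\HP^n$}
We treat positive and zero curvature separately.

\vspace{0.3cm}
\noindent\textbf{Case I.} Suppose that $\kappa=1$. If $s=0$, or if $p=p'=0$, then $E$ has a parallel line subbundle. It is a horizontal minimal two-sphere of constant curvature in $\CP^{2n+1}$, hence a Veronese surface. By (\ref{D}), horizontality is the condition on $\iota$ in Theorem \ref{main}(1), and $N=a_\lambda^2+a_{\lambda+2}^2$ gives the stated curvature. The converse follows from Section 2.2.

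\begin{prop}\label{nonsplit}
If $\kappa=1$, $s\neq0$ and $(p,p')\neq(0,0)$, then $f$ is congruent to a surface of type \emph{(2)}.
\end{prop}

\emph{Proof}. We may assume $p\neq0$. The forms $p\,dz$ and $p'd\bar z$ take values in $\mathrm{Hom}(L,JL)\cong L^{-2}$ and have constant length. So $\deg L=-1$. Moreover $p'=0$, since otherwise $\deg L=1$.

Choose a unit section $e$ of $L$ over $SU(2)$ of weight $1$, and write
\[
De=\vartheta e+p\,Je+e',\qquad\bar De=-\bar\vartheta e+e'',\qquad e',e''\perp E .
\]
Now $p$ is a function on $S^2$ of constant modulus. After changing the phase of $e$, it is a positive constant. The $Je$-component of $Fe$ is $2p\bar\vartheta$, so $\vartheta=0$. By (\ref{quat}), $L$ is an eigenbundle of $y^2A^*A$ with constant eigenvalue $\mu=|e'|^2$. The harmonic map equation $[\nabla_{\bar z},A]=0$ says that $\bar De'$ has no $E^\perp$-component. Therefore $\bar De'=-\mu e$.

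The antilinear operator $\mathcal D=JD$ preserves functions of weight $1$. Since $DJ=J\bar D$, it satisfies $\mathcal D^2=-\bar DD$. We obtain
\[
\mathcal De=-pe+Je',\qquad\mathcal D^2e+p\,\mathcal De-\mu e=0 .
\]
Define real numbers $0\leq m_1<m_2$ by $m_2-m_1=p$ and $m_1m_2=\mu$, and put
\[
e_1=\frac{m_1e+Je'}{m_1+m_2},\qquad e_2=\frac{m_2e-Je'}{m_1+m_2}.
\]
Then $e=e_1+e_2$, $\mathcal De_1=m_1e_1$ and $\mathcal De_2=-m_2e_2$. The vectors $e_1,Je_1,e_2,Je_2$ are mutually orthogonal, and $|e_l|^2=m_l/(m_1+m_2)$.

If $m_l\neq0$, then $e_l$ is an eigenfunction of $-\bar DD$ of weight $1$ with eigenvalue $m_l^2$. By (\ref{D}) and the Peter--Weyl theorem, $m_l$ is an integer and $e_l=|e_l|\,\iota_l(gu_1)$ for a linear map $\iota_l:V_{2m_l-1}\to\C^m$. The equations for $\mathcal De_l$ become
\[
J\iota_1=\iota_1J_{m_1},\qquad J\iota_2=-\iota_2J_{m_2}.
\]
The orthogonality relations therefore give $(\iota_l(gu_{\pm1}),\iota_k(gu_{\pm1}))=\delta_{kl}$. By Lemma \ref{rep}, $\iota_1\oplus\iota_2$ is an isometric embedding. So $f$ is of type (2).

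Conversely, for a map of type (2) the same formulas give $De=pJe+e'$ with $e'\perp E$, $\bar De\perp E$ and $\bar De'=-m_1m_2e$. So the map is harmonic, and hence conformal. Its metric is given by
\[
N=|e'|^2+|\bar De|^2=m_1m_2+\sum_l\frac{m_l(m_l^2-1)}{m_1+m_2}=m_1^2+m_2^2-1 .
\]
This completes the proof.\hfill$\Box$

\vspace{0.3cm}
\noindent\textbf{Case II.} Suppose that $\kappa=0$.

\begin{lem}\label{flatframe}
There is a unitary frame $\sigma=(e,Je)$ of $E$ on $\C$ such that $a=\sigma^*\p\sigma$ is a constant traceless matrix, and either $a=0$ or $[a,a^*]\neq0$. If $E$ has a parallel line subbundle, then $F=0$.
\end{lem}

\emph{Proof}. If $F=0$, take a parallel frame. Suppose $F\neq0$. A parallel line subbundle is then an eigenbundle of $F$, so it exists only if $p=p'=0$.

In that case $L$ is harmonic in $\CP^{2n+1}$. The squared norms $l_0,l_{-1}$ of its two second fundamental forms are constant and different. Along its harmonic sequence, $\p\pb\log l_k=l_{k+1}-2l_k+l_{k-1}$ whenever $l_k>0$ (see \cite{BJRW}). So the $l_k\geq0$ form a nonconstant arithmetic progression, which must reach $0$. This gives a holomorphic or antiholomorphic curve with flat metric in $\CP^{2n+1}$. That is impossible, because the kernel $e^{czw}$, $c>0$, has infinite rank \cite{Ca1}.

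So we may assume that $p$ is a positive constant. By (\ref{ds}), the four matrix units of the frame $(e,Je)$ are polynomials with constant coefficients in $F$, $\nabla_zF$ and $\nabla_{\bar z}F$. By Proposition \ref{const}(b), their covariant derivatives have constant entries. These derivatives are the commutators of the matrix units with $a$. Hence $a$ is constant, and $[a,a^*]=F\neq0$.\hfill$\Box$

\vspace{0.3cm}

We view $\sigma$ as an $m\times2$ matrix. At $\zeta=1$, equation (\ref{lap}) applies to constant vectors. Projecting it to $E$ and using $aa^*+a^*a=|a|^2$, we get
\begin{equation}\label{helm}
\p\pb\sigma=(\pb\sigma)a-(\p\sigma)a^*-c\,\sigma,\qquad c=\tfrac12(N-|a|^2).
\end{equation}
Let $\pm\beta$ be the eigenvalues of $a$, and put $\chi_\xi=\exp(\xi z-\bar\xi\bar z)$ for $\xi\in\C$.

\begin{lem}\label{trig}
The frame is a finite sum $\sigma=\sum_\xi\chi_\xi\,\sigma_\xi$ with constant matrices $\sigma_\xi$. Moreover $\sigma_{\xi'}^*\sigma_\xi=0$ unless $\xi-\xi'\in\{0,\pm2\beta\}$.
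\end{lem}

\emph{Proof}. Let $\cT$ be the span of $1$ and $\chi_{\pm2\beta}$. We claim that the entries of $(D_1\sigma)^*D_2\sigma$ lie in $\cT$ for all monomials $D_1,D_2$ in $\p,\pb$. We use induction on the total order $r$. The cases $r\leq1$ are known, so let $r\geq2$.

Modulo $\cT$, the Leibniz rule lets us move derivatives from one factor to the other, and (\ref{helm}) disposes of $\sigma^*\p^k\pb^{r-k}\sigma$ for $0<k<r$. So it suffices to treat $C=\sigma^*\p^r\sigma$. Modulo $\cT$, equation (\ref{helm}) gives
\[
\sigma^*\p^r\pb\sigma\equiv-Ca^*,\qquad
(\p\sigma)^*\p^r\sigma\equiv-(\p\pb\sigma)^*\p^{r-1}\sigma\equiv a^*C .
\]
Adding these, we find $\pb C\equiv[a^*,C]$. The function $C$ is bounded, and $\mathrm{ad}\,a^*$ has eigenvalues $0,\pm2\bar\beta$. So the Fourier transform of $C$ is supported on the frequencies $0,\pm2\beta$. By boundedness, $C$ has entries in $\cT$. This proves the claim.

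By analyticity, the entries of $z\mapsto\sigma(z+u')^*\sigma(z+u)$ lie in $\cT$ for all $u,u'\in\C$. Choose $z_0$ with $\chi_{2\beta}(z_0)=e^{2\pi i/3}$, or $z_0=0$ if $\beta=0$. Stack $\sigma(z)$, $\sigma(z+z_0)$ and $\sigma(z+2z_0)$ into a $3m\times2$ matrix $\hat\sigma(z)$. Then $\hat\sigma(z+u')^*\hat\sigma(z+u)$ is independent of $z$. So translations act unitarily on the finite dimensional span of the columns of the matrices $\hat\sigma(z)$. Diagonalizing this action shows that $\sigma$ is a finite sum of characters. The last assertion follows by expanding $\sigma(z+u')^*\sigma(z+u)$ in the characters of $u$ and $u'$.\hfill$\Box$

\begin{prop}\label{flat}
If $\kappa=0$, then $f$ is congruent to a surface of type \emph{(3)}.
\end{prop}

\emph{Proof}. We first show that $\sigma_{\xi'}^*\sigma_\xi=0$ whenever $\xi\neq\xi'$. By Lemma \ref{trig} we may assume $\beta\neq0$, so that $[a,a^*]\neq0$. After a rotation of $z$ and a constant change of frame in $SU(2)$,
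\[
a=\begin{pmatrix}0&s_1+s_2\\ s_1-s_2&0\end{pmatrix},\qquad s_1>s_2>0,\qquad\beta=\sqrt{s_1^2-s_2^2}.
\]
For $\xi=\xi_1+i\xi_2$, equation (\ref{helm}) reads $\sigma_\xi h_\xi=\epsilon_\xi\sigma_\xi$, where
\[
\epsilon_\xi=|\xi|^2-c,\qquad h_\xi=\bar\xi a+\xi a^*=2\begin{pmatrix}0&s_1\xi_1-is_2\xi_2\\ s_1\xi_1+is_2\xi_2&0\end{pmatrix}.
\]
So every frequency which occurs satisfies
\begin{equation}\label{fermi}
(|\xi|^2-c)^2=4s_1^2\xi_1^2+4s_2^2\xi_2^2 .
\end{equation}
If $\xi\neq0$, then $\epsilon_\xi\neq0$, and the rows of $\sigma_\xi$ are multiples of $(1,\bar\eta)$, where $\eta=2(s_1\xi_1+is_2\xi_2)/\epsilon_\xi$ has modulus one.

We claim that $c\geq0$. Otherwise $\epsilon_\xi>|\xi|^2$ for all $\xi$, and $\sigma_\xi^*\sigma_\xi=\frac12|\sigma_\xi|^2(1+h_\xi/\epsilon_\xi)$. The mean values of $\sigma^*\sigma$ and $\sigma^*\p\sigma$ give $\sum|\sigma_\xi|^2=2$ and $\sum\xi\,\sigma_\xi^*\sigma_\xi=a$. The matrices $1,a,a^*$ are linearly independent. Comparing the coefficients of $a$, we get $\sum|\sigma_\xi|^2|\xi|^2/\epsilon_\xi=2$, a contradiction.

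Suppose that $\xi=x_1+ix_2+\beta$ and $\xi'=x_1+ix_2-\beta$ both satisfy (\ref{fermi}), and put $\rho=x_1^2+x_2^2$. The difference and the sum of the two equations give
\[
x_1(\rho-c-s_1^2-s_2^2)=0,\qquad(\rho+\beta^2-c)^2-4s_2^2\rho-4s_1^2\beta^2=0 .
\]
If $x_1\neq0$, these imply $s_2^2(c+s_2^2)=0$, which is false. So $x_1=0$, and $x_2$ takes at most four values. For each of them $\epsilon_{\xi'}=\epsilon_\xi$, and the number $\eta$ belonging to $\xi'$ is $-\bar\eta$. Therefore
\[
\sigma_{\xi'}^*\sigma_\xi=b(x_2)\begin{pmatrix}1&\bar\eta\\-\bar\eta&-\bar\eta^2\end{pmatrix}\quad\text{for some }b(x_2)\in\C,\qquad
\frac{\operatorname{Im}\eta}{\operatorname{Re}\eta}=\frac{s_2x_2}{s_1\beta}.
\]
The coefficients of $\chi_{2\beta}$ in $\sigma^*\sigma$ and $\sigma^*\p\sigma$ vanish. Thus $\sum b\,\bar\eta^k=\sum b\,x_2\bar\eta^k=0$ for $k=0,1,2$. With $b'=b/\operatorname{Re}\eta$, this gives $\sum b'\bar\eta^k=0$ for $k=-1,\ldots,3$. The numbers $\eta$ are distinct and there are at most four of them. By Vandermonde's determinant, all $b$ vanish.

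So the ranges of the $\sigma_\xi$ are mutually orthogonal. Let $U(z)$ act as $\chi_\xi(z)$ on the range of $\sigma_\xi$, and as the identity on the orthogonal complement of all these ranges. Then $U(z)\sigma(u)=\sigma(z+u)$. Since $\sigma=(e,Je)$, the unitary map $U(z)$ commutes with $J$. Hence $U$ is a homomorphism from $\R^2$ to $Sp(n+1)$, and we may conjugate it into the diagonal torus. In Euclidean coordinates $x$ for the induced metric, $f=[Z]$ with $Z=(q_le^{i\langle k_l,x\rangle})_l$ and $|Z|=1$.

For any such $Z$, the component of $\p_vZ$ along $\mathbf HZ$ is $\ba(v)Z$. The map $[Z]$ is isometric if and only if $|\p_vZ-\ba(v)Z|=|v|$ for all $v$. It is then harmonic if and only if $\sum_v(\p_v-\ba(v))^2Z=-2Z$, where $v$ runs over an orthonormal basis. These are the two conditions (\ref{flatcond}), so the converse holds as well.\hfill$\Box$

\vspace{0.3cm}
\noindent\textbf{\emph{Remark}}. A flat minimal surface in $\HP^n$ need not be totally real. With $\theta_l=l\pi/(n+1)$, the map
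\[
x\mapsto\Big[\exp\big(2(x_1\cos\theta_l+x_2\sin\theta_l)(i\cos\theta_l+j\sin\theta_l)\big)\Big]_{0\leq l\leq n}
\]
is congruent to a map of type (3) with $\ba(v)=v_1i+v_2j$, so $F\neq0$. For $n=1$ it is the Clifford torus in $S^4$.

\vspace{0.3cm}

\emph{Proof of Theorem \ref{main}}. Theorem \ref{unitary} gives $K\geq0$ and the factorization $f=\tilde f\circ\gamma$. For $K>0$, Case I and Proposition \ref{nonsplit} give the types (1) and (2). For $K=0$, Proposition \ref{flat} gives type (3). The converse statements were checked along the way.\hfill$\Box$

\vspace{0.3cm}

\emph{Proof of Corollary \ref{cpn}}. Pass to the universal cover and embed $\CP^n$ in $\HP^n$. Then $K\geq0$, and the extension $\tilde f$ stays in $\CP^n$ by analyticity. If $K>0$, it is a Veronese surface by \cite{BO,BJRW}, and so has constant K\"ahler angle. If $K=0$, the tautological line bundle of $\CP^n$ is a parallel subbundle of $E$. By Lemma \ref{flatframe} it is flat. Its curvature is a nonzero multiple of the pull-back of the K\"ahler form, so the surface is totally real.\hfill$\Box$

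\vspace{0.3cm}

Theorem \ref{unitary} reduces the local problem in any irreducible symmetric space of compact type to minimal immersions of the round sphere and of the Euclidean plane. Lemma \ref{tame} is specific to rank two, and we do not know the answer to the following.

\begin{prob}
Is every flat minimal surface in an irreducible symmetric space of compact type a piece of an orbit of an abelian group of isometries?
\end{prob}

\begin{thebibliography}{99}
\bibitem{BO} S. Bando and Y. Ohnita, {\it Minimal $2$-spheres with constant curvature in $P_n(\C)$}, J. Math. Soc. Japan 39 (1987), 477--487.
\bibitem{BJRW} J. Bolton, G.R. Jensen, M. Rigoli and L.M. Woodward, {\it On conformal minimal immersions of $S^2$ into $\C P^n$}, Math. Ann. 279 (1988), 599--620.
\bibitem{Br} R.L. Bryant, {\it Minimal surfaces of constant curvature in $S^n$}, Trans. Amer. Math. Soc. 290 (1985), 259--271.
\bibitem{Ca1} E. Calabi, {\it Isometric imbedding of complex manifolds}, Ann. of Math. 58 (1953), 1--23.
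\bibitem{Ca2} E. Calabi, {\it Minimal immersions of surfaces in Euclidean spheres}, J. Diff. Geom. 1 (1967), 111--125.
\bibitem{DW} M.P. do Carmo and N.R. Wallach, {\it Minimal immersions of spheres into spheres}, Ann. of Math. 93 (1971), 43--62.
\bibitem{DH} C. Duan and L. He, {\it The space of totally real flat minimal surfaces in the quaternionic projective space $\mathbb HP^3$}, arXiv:2409.11931.
\bibitem{FH} J. Fei and L. He, {\it Classification of homogeneous minimal immersions from $S^2$ to $\mathbb HP^n$}, Ann. Mat. Pura Appl. 196 (2017), 2213--2237.
\bibitem{FPX} J. Fei, C.K. Peng and X.W. Xu, {\it Minimal two-spheres with constant curvature in the quaternionic projective space}, Sci. China Math. 63 (2020), 993--1006; arXiv:1806.08483.
\bibitem{HJ} L. He and X.X. Jiao, {\it Classification of conformal minimal immersions of constant curvature from $S^2$ to $HP^2$}, Math. Ann. 359 (2014), 663--694.
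\bibitem{HZ} L. He and X. Zhou, {\it Totally real flat minimal surfaces in quaternionic projective spaces}, arXiv:1903.04156.
\bibitem{JJ2} X.X. Jiao and Z.H. Jie, {\it Strongly isotropic minimal two-spheres of constant curvature in complex hyperquadrics and quaternionic projective spaces}, arXiv:2612.03726.
\bibitem{JJ1} Z.H. Jie and X.X. Jiao, {\it Veronese classification of constant-curvature minimal two-spheres in quaternionic projective spaces}, arXiv:2612.00851.
\bibitem{Ke1} K. Kenmotsu, {\it On minimal immersions of $\R^2$ into $P^n(\C)$}, J. Math. Soc. Japan 37 (1985), 665--682.
\bibitem{Ke2} K. Kenmotsu, {\it On Veronese--Bor\r{u}vka spheres}, Arch. Math. (Brno) 33 (1997), 37--40.
\bibitem{KM} K. Kenmotsu and K. Masuda, {\it On minimal surfaces of constant curvature in two-dimensional complex space form}, J. Reine Angew. Math. 523 (2000), 69--101.
\bibitem{Oh1} Y. Ohnita, {\it Minimal surfaces with constant curvature and K\"ahler angle in complex space forms}, Tsukuba J. Math. 13 (1989), 191--207.
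\bibitem{Oh2} Y. Ohnita, {\it Homogeneous harmonic maps into complex projective spaces}, Tokyo J. Math. 13 (1990), 87--116.
\bibitem{PR} R. Pacheco and M.U. Rehman, {\it Constantly curved minimal immersions of the two-sphere in unitary groups}, arXiv:2609.12962.
\bibitem{PS} A. Pressley and G. Segal, {\it Loop groups}, Oxford University Press, 1986.
\bibitem{Se} G. Segal, {\it Loop groups and harmonic maps}, in Advances in homotopy theory (Cortona, 1988), Cambridge University Press, 1989, 153--164.
\bibitem{Uh} K. Uhlenbeck, {\it Harmonic maps into Lie groups (classical solutions of the chiral model)}, J. Diff. Geom. 30 (1989), 1--50.
\bibitem{Vi} A. Vitter, {\it The lemma of the logarithmic derivative in several complex variables}, Duke Math. J. 44 (1977), 89--104.
\bibitem{Wa} N.R. Wallach, {\it Extension of locally defined minimal immersions into spheres}, Arch. Math. 21 (1970), 210--213.
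\end{thebibliography}
\end{document}
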